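# An unknot of bounded distortion can be untied with bounded distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every unknot of distortion at most $L$ can be deformed to a round circle through curves whose distortion is bounded in terms of $L$ alone. The same holds for two curves of any knot type, with a bound that also depends on the tunnel number.

## 1. Introduction

In this paper a *knot* is a piecewise smooth simple closed curve $K$ in $\mathbb R^3$. Its *distortion* is
$$\delta(K)=\sup_{x\neq y\in K}\frac{d_K(x,y)}{|x-y|},$$
where $d_K(x,y)$ is the length of the shorter arc of $K$ between $x$ and $y$. Thus $\delta(K)$ refers to the curve, not to its knot type. An isotopy has distortion at most $L$ if all its curves do. The *tunnel number* of $K$ is the Heegaard genus of its exterior minus one. It is smaller than the bridge number.

Gromov [8] asked whether every knot type has a representative of distortion less than $100$. Pardon [15] showed that this is false, and Gromov and Guth [9] gave a second proof. Further lower bounds are due to Denne and Sullivan [3], to Blair, Campisi, Taylor and Tomova [1], and to Vasudevan [20]. All these results concern single curves.

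Here we consider the one-parameter problem. If an unknot has distortion at most $L$, can it be untied with distortion bounded in terms of $L$? Barriers to untying are a classical subject for other measures of complexity, such as the Möbius energy [6] and the length of a thick rope [2]. For thick ropes, compactness gives some bound on the barrier, although for thick spheres in high dimensions no computable bound exists [14].

For distortion there is no compactness, because a curve can be entangled at arbitrarily many scales. The finite stages of Fox's wild curve [5] are unknots of uniformly bounded distortion with a wild limit. So they cannot even be straightened by uniformly bi-Lipschitz homeomorphisms of $\mathbb R^3$. To our knowledge, the existence of a bound was open for every knot type. We prove that a bound always exists.

**Theorem 1.** *For all $L$ and $t$ there is $L'$ such that any two isotopic knots, of distortion at most $L$ and tunnel number at most $t$, are joined by an isotopy of distortion at most $L'$.*

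**Corollary 1.1.** *For every $L$ there is $L'$ such that every unknot of distortion at most $L$ is joined to a round circle by an isotopy of distortion at most $L'$.*

The proof gives no explicit value of $L'$. We do not know whether the dependence on $t$ is necessary.

In Section 2 we change the edge lengths of a polygon until it has long straight segments at every scale. Such a polygon is cut by nested round spheres into pieces of bounded geometry. The use of spheres with few punctures comes from [15], and compressions of such spheres appear in [1]. Our difficulty is that compressions can trigger one another in arbitrarily long chains, with apparently growing complexity. In Section 3 we show that this growth can be avoided. In Section 4 we realize each compression by an isotopy and prove Theorem 1 and its corollary.

## 2. Porous polygons

**Definition 1.** A polygon is *$c$-porous* if each of its subarcs, of length $r$ say, contains a straight segment of length $cr$.

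Let $g:\mathbb R\to\mathbb R^3$ be measurable with $|g|\le1$, and let $g_I$ be its mean on an interval $I$. For a nonnegative function $w$, put
$$w(I)=\int_Iw,\qquad e_w(I)=\Big|\int_I(g-g_I)\,w\Big|.$$
The quantity $e_w(I)$ is subadditive in $w$, vanishes for constant $w$, and is at most $2w(I)$. For $z=x+iy$ with $y>0$, let $P_z(s)=y/(\pi|s-z|^2)$ be the Poisson kernel.

The first lemma magnifies an arbitrarily small interval to a definite size, while hardly changing the mean of $g$ on any interval. Its proof is a stopping time argument of the kind used for bounded analytic functions [7, Chapter VIII].

**Lemma 1.** *For every small $\theta>0$ there are $n$ and $c>0$ with the following property. Let $g$ be as above, let $w$ be positive and continuous on $J=[-1,1]$, and let $y_*>0$. Then there are points $z_1,\dots,z_n$ in the upper half-plane with $|z_i|\le1/8$, numbers $a_i\ge0$, and a positive Lipschitz function $\varphi$ on $J$, such that:*

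(a) $\int_J\varphi w=\int_Jw$ *and* $\int_Jg\varphi w=\int_Jgw$;

(b) $\varphi=1$ *outside* $[-\frac34,\frac34]$, $\int_J|\varphi-1|\le\theta$, *and* $e_\varphi(I)\le\theta\varphi(I)$ *for all intervals* $I\subset J$;

(c) $\varphi$ *is within a factor* $2$ *of* $1+\sum a_iP_{z_i}$, *and* $|\varphi'|\le10\varphi/d$, *where* $d(s)=\min_i|s-z_i|$;

(d) *for some $i$, we have* $\operatorname{Im}z_i\le y_*$ *and* $a_i\ge c$.

*Proof.* Put $\eta=\theta/100$. Let $u=(u_1,u_2,u_3)$ be the Poisson integral of $g$, and let $E=(E_1,E_2,E_3)$ be holomorphic with $|E_k|=\exp u_k$.

1\. There is $\varepsilon=\varepsilon(\eta)>0$ with the following property. Suppose that $x$ is real, and that $|E-E(z')|\le\varepsilon$ on a path crossing the half-annulus $r\le|\zeta-x|\le2r$. Then
$$|g_H-u(z')|\le\eta\quad\text{for all intervals }H\subset[x-8r,x+8r]\text{ with }|H|\ge\eta r/3.$$

To see this, normalize $x=0$ and $r=1$. By Hall's lemma [7, Chapter VIII], the harmonic measure of the path, seen from a fixed small disk around $3i$, is at least an absolute constant. Take a sequence of counterexamples with $\varepsilon\to0$. By the two-constants theorem, $E-E(z')$ tends to zero on this disk, and so does $u-u(z')$. Any weak-$*$ limit of $g-u(z')$ then has vanishing Poisson integral, and so is zero. Hence the means of $g-u(z')$ on the intervals $H$ tend uniformly to zero, a contradiction.

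2\. We define a random sequence $\zeta_j=x_j+iy_j$, starting from $\zeta_0=ih$. If $y_j\le y_*$, put $\zeta_{j+1}=\zeta_j$. Otherwise, run Brownian motion from $\zeta_j$, and let $\zeta_{j+1}$ be the first point at which one of the following happens:

- $|E-E(\zeta_j)|$ reaches $\varepsilon$;
- the height reaches $y_*$;
- the path reaches the boundary of the axis-parallel square with center $\zeta_j$ and side $2y_j$.

The bottom of the square is on the real axis. So each step ends in one of the first two ways with conditional probability at least $1/4$. As $E(\zeta_j)$ is a martingale with $|E|^2\le3e^2$, the expected number of steps ending in the first way is at most $3e^2/\varepsilon^2$. Hence there is $N=N(\varepsilon)$ such that $y_N\le y_*$ with probability at least $1/2$. We take $h=2^{-N-4}$, so that $|\zeta_j|\le1/8$ for $j\le N$.

3\. Let $z'=x'+iy'$ and $z=x+iy$ be consecutive terms of the sequence. We claim that, for every interval $I$,
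$$e_{P_z}(I)\le8\eta\,P_z(I)+200\,P_{z'}(I).\tag{1}$$

Write $d_I$ for the distance from $z$ to $I$. If $y\ge y'/2$ or $d_I\ge y'$, then $P_z\le100P_{z'}$ on $I$. If $d_I<y'\le|I|$, then $P_{z'}(I)\ge1/100$. In these cases (1) is clear. If $|I|\le\eta d_I$, then $P_z$ varies on $I$ by a factor of at most $1+3\eta$, so $e_{P_z}(I)\le6\eta P_z(I)$.

In the remaining case, bisect $I$ repeatedly until each piece $H$ satisfies $|H|\le\eta d_H$. Then $|H|\ge\eta d_H/3$ and $y\le d_H\le2y'$. The Brownian path from $z'$ to $z$ crosses the half-annulus centered at $x$ with $r=\min(d_H,y'/2)$. By step 1, every $g_H$ is within $\eta$ of $u(z')$, and hence within $2\eta$ of $g_I$. Adding the estimates for the pieces gives (1).

4\. Put $\rho=\theta/2000$, $M=\sum_{j=0}^N\rho^j$ and $\nu=\sum_{j=0}^N\rho^jP_{\zeta_j}$. By (1),
$$e_\nu(I)\le\tfrac\theta4\,\nu(I)+2|I|/h.\tag{2}$$
The function $z\mapsto P_z(s)$ is harmonic, and bounded above any positive height. So the expectation of $\nu$ is $MP_{\zeta_0}$.

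Let $\chi$ be the piecewise linear function equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $[-\frac34,\frac34]$. Consider the random vector
$$\Big(\int\chi\nu w,\ \int g\chi\nu w,\ \mathbf 1_{\{y_N\le y_*\}}\Big)\in\mathbb R^5.$$
By Carathéodory's theorem, its mean is a convex combination of six of its values. Let $\bar\nu$ be the same combination of the six functions $\nu$, and put
$$\varphi=1+\kappa\chi\,(\bar\nu-MP_{\zeta_0}),\qquad\kappa=\theta h/100.$$
Write $\kappa\bar\nu=\sum a_iP_{z_i}$, with $n=6(N+1)$ terms.

Property (a) holds by construction. The sequences with $y_N\le y_*$ have total weight at least $1/2$, which gives (d) with $c=\kappa\rho^N/12$. Since $\bar\nu\le1$ outside $[-\frac12,\frac12]$, we have $|\varphi-1-\kappa\bar\nu|\le3\kappa/h$. Together with (2) and the inequality $|P_z'(s)|\le2P_z(s)/|s-z|$, this gives (b) and (c). $\square$

**Lemma 2.** *For every $L$ there is $c>0$ such that every polygonal knot of distortion at most $L$ is joined to a $c$-porous polygon by an isotopy of distortion at most $2L$.*

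*Proof.* Scale the polygon to length one, and let $g$ be its unit tangent, defined on $\mathbb R/\mathbb Z$. Then $|g_I|\ge1/L$ whenever $|I|\le1/2$. For a positive continuous $w$ with $\int gw=0$, the curve $\gamma_w(s)=\int_0^sgw$ is a closed polygon with the same edge directions. Suppose that
$$e_w(I)\le w(I)/(2L)\quad\text{whenever }|I|\le1/2.\tag{3}$$
Then $|\int_Igw|\ge w(I)/(2L)$, so $\gamma_w$ is embedded and has distortion at most $2L$. These conditions on $w$ are convex, and they hold for $w=1$. So it suffices to find such a $w$ with $\gamma_w$ porous.

1\. *Construction.* Fix a small $\theta$. We define weights $w_k$ and partitions $\mathcal J_k$ of the circle into intervals, starting from $w_0=1$ and four equal intervals. They will have two properties:

- on each $J\in\mathcal J_k$, the function $\log w_k$ has Lipschitz constant at most $\theta/|J|$;
- the lengths of adjacent intervals of $\mathcal J_k$ differ by a factor of at most $2$.

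Rescale $J\in\mathcal J_k$ to $[-1,1]$, and apply Lemma 1 to $w_k$, with $2y_*$ smaller than the shortest rescaled edge. Put $w_{k+1}=\varphi w_k$ on $J$. Bisect $J$ repeatedly until each piece $H$ satisfies
$$|H|\le\sigma\min\big(\tfrac12,\min_Hd\big),\qquad\sigma=\theta/20.$$
These pieces form $\mathcal J_{k+1}$.

The first property persists by (c). The second persists inside $J$ because $d$ is $1$-Lipschitz. It persists across the ends of $J$ because the end pieces have the same relative length in every $J$.

The piece containing a point $s$ has length at least $\frac\sigma3\min(\frac12,d(s))$. As there are only $n$ points $z_i$, we have the following, with $c_1=c_1(\theta)>0$.

$(*)$ The middle third of any interval $I'\subset J$ meets a piece of length at least $c_1|I'|$.

We stop at a generation $k_0\ge1$ in which all intervals are shorter than the shortest edge, and put $w=w_{k_0}$. By (a), the integrals of $w_l$ and $gw_l$ over $J\in\mathcal J_k$ do not depend on $l\ge k$. In particular $\int gw=0$. Call $w(J)$ the *mass* of $J$. Adjacent intervals of one generation have masses within a factor $3$. By (b), each piece has at most half the mass of its parent.

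2\. *Proof of (3).* The constants in $O(\theta)$ below are absolute. Let $k$ be the first generation with an interval contained in $I$. If there is none, let $k=k_0$. We first show that $e_{w_k}(I)=O(\theta)w_k(I)$.

This is trivial for $k=0$. Otherwise $I$ lies in two adjacent intervals of $\mathcal J_{k-1}$, on which $w_{k-1}$ is constant up to a factor $1+O(\theta)$. If $I$ lies in one of them, (b) gives the claim. If not, then for each of the two intervals $J$, either $\varphi=1$ on $I\cap J$ or $|I\cap J|\ge|J|/8$. So $\int_I|\varphi-1|=O(\theta)|I|$, and the claim follows again.

Each later step changes the integrals over $I$ only through the two intervals $J$ containing the ends of $I$, and by $O(\theta)w(J)$. In generation $k$ these intervals are adjacent to intervals contained in $I$, so their masses are at most $3w(I)$. Afterwards their masses decrease geometrically. Therefore $e_w(I)=O(\theta)w(I)$, and (3) holds when $\theta$ is a small multiple of $1/L$.

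3\. *Porosity.* Here "definite" means bounded below in terms of $\theta$.

First, every $J\in\mathcal J_k$ has a subinterval which is free of vertices and carries a definite fraction of its mass. For $k=k_0$, this holds because $J$ has at most one vertex. For $k<k_0$, take the point $x+iy$ given by (d). One of $(x-y,x)$ and $(x,x+y)$ is free of vertices. By $(*)$ it contains a piece of length at least $c_1y$, and by (c) and (d) this piece has a definite fraction of the mass.

Now let $I$ be an interval with $|I|\le1/2$. If it contains no interval of any generation, it has at most two vertices and we are done. Otherwise let $k$ be as in step 2. It suffices to find an interval of $\mathcal J_k$ in $I$ with a definite fraction of $w(I)$. This is clear for $k=0$.

For $k>0$, property (c) shows that a definite fraction of $w(I)$ comes from one term, $1$ or $a_iP_{z_i}$, on one $J\in\mathcal J_{k-1}$. A definite fraction of the integral of this term over $I\cap J$ lies in a subinterval $I'$ on which the term varies by a factor of at most $4$. By $(*)$, some piece meeting $I'$ has a definite fraction of $w(I)$. This piece is contained in $I$, or is adjacent to a piece contained in $I$, as required. Longer intervals are handled by bisecting them. $\square$

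## 3. Compressing punctured spheres along finitely many curves

Fix a knot $K\subset S^3$. Unless stated otherwise, spheres are transverse to $K$ and meet it. Their *punctures* are their points of intersection with $K$.

**Definition 2.** A *region* is a connected compact submanifold $Y\subset S^3$ bounded by such spheres. We write $Y^\circ$ for the exterior of $K\cap Y$ in $Y$. It is irreducible.

A curve on a sphere is *essential* if there are punctures on both sides of it. A boundary sphere *compresses in $Y$* if one of its essential curves bounds a disk in $Y^\circ$. Compressing along this disk replaces the sphere by two spheres, which share its punctures between them.

**Definition 3.** Two disjoint spheres are *unlinked* if the punctures of one lie in a single component of $K$ minus the other. Equivalently, exactly two components of $K$ minus both spheres join one to the other. Otherwise they are *linked*.

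A sphere $F\subset Y$ is *far* from a boundary sphere $\Sigma$ of $Y$ if there are nine disjoint spheres in $Y$, each separating $\Sigma$ from $F$, such that the eleven spheres are pairwise unlinked.

Being unlinked passes to subsets of the punctures. Being far survives a compression of $F$ along a disk $D\subset Y^\circ$. Indeed, surger the nine spheres along innermost disks of $D$, each time keeping the component that separates $\Sigma$ from $F$. They end up disjoint from $D$, so they separate $\Sigma$ from both new spheres.

We use the following form of the theorem of Jaco [10]; see Wu [21].

**Handle addition theorem.** *Let $S_0$ be a compressible surface in the boundary of an orientable $3$-manifold, and let $a\subset S_0$ be a simple closed curve with $S_0-a$ incompressible. After a $2$-handle is attached along $a$, the surface obtained from $S_0$ is incompressible.*

**Lemma 3.** *Let $F$ be far from $\Sigma$ in $Y$. Let $A\subset Y^\circ$ be an annulus joining an essential curve $a\subset\Sigma$ to $F$, with interior disjoint from $\Sigma\cup F$. Let $S_0$ be obtained from $\Sigma\cap Y^\circ$ by cutting along some essential curves, disjoint from one another and from $a$. If $S_0$ is compressible in $Y^\circ$, then so is $S_0-a$.*

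*Proof.* Suppose that $S_0-a$ is incompressible. The annulus $A$ cuts the shell of $S^3$ between $\Sigma$ and $F$ into two parts, $U_1$ and $U_2$. Exactly two arcs of $K$ cross this shell. As the eleven spheres are pairwise unlinked, all punctures of the nine intermediate spheres lie on these two arcs. After surgery along disks in $A$, each of the nine meets $A$ in an odd number of core curves.

1\. *Suppose that both arcs lie in $U_1$.* An intermediate sphere meets $U_2$ in planar surfaces without punctures, and one of these has an odd number of boundary curves. Extend it along parallel copies of $A$ in $U_1$. We get a planar surface $Q\subset Y^\circ$ whose boundary is an odd number of curves in $S_0$ parallel to $a$. Choose such a $Q$ with the fewest boundary curves. Then $Q$ is incompressible and has at least three boundary curves.

Take a compressing disk $D$ for $S_0$ whose boundary meets $\partial Q$ minimally, and remove the circles of $D\cap Q$. An outermost arc of $D\cap Q$ cuts off a half-disk, whose other side is an arc $\beta\subset S_0$. Surger $Q$ along this half-disk.

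If $\beta$ joins two different curves of $\partial Q$, it spans an annulus between them. The new boundary curve is then trivial, and capping it contradicts the choice of $Q$. So $\beta$ has both ends on one extreme curve of $\partial Q$. It divides the disk of $\Sigma$ beyond that curve into two parts, both punctured.

A component of the surgered surface has one new boundary curve, and its other boundary curves are parallel to $a$. After a $2$-handle is attached along $a$, it caps off to a compressing disk for the surface obtained from $S_0$. This contradicts the handle addition theorem.

2\. *Suppose that each $U_i$ contains one of the arcs.* Then $a$ has odd linking number with $K$. On each of the nine spheres choose an innermost disk cut off by $A$. Five of these lie on the same side of $A$. Extend them along parallel copies of $A$ on the other side.

We get disjoint punctured disks $\Delta_1,\dots,\Delta_5$ in $Y$, whose boundaries $a_1,\dots,a_5\subset S_0$ are consecutive parallel copies of $a$. Compress their union in $Y^\circ$ as far as possible, discarding closed components. Each $\Delta_j$ has an odd number of punctures.

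The disks $\Delta_j$ and $\Delta_{j+1}$, with an annulus in $\Sigma$, bound a ball $V_j\subset S^3$ lying between them. The number of arcs of $K\cap V_j$ joining the two disks is odd, and it is at most two because their punctures are unlinked. So it is one.

Take a compressing disk $D$ for $S_0$ whose boundary meets the $a_j$ minimally, and remove its circles of intersection with the $\Delta_j$. An outermost arc of $D\cap\Delta_3$ cuts off a half-disk $D_0$. Up to symmetry, the arc $D_0\cap\partial D$ meets the curves in the order $a_3,a_2,a_1,a_1,a_2,a_3$. Hence $D_0$ meets each of $\Delta_1,\Delta_2,\Delta_3$ in one arc, and each of $V_1,V_2$ in one rectangle.

Each of these arcs divides its disk into an odd half and an even half, according to the number of punctures. Each rectangle divides its ball into two balls. By parity, one of them joins the even halves, and no arc of $K$ crosses it from one even half to the other.

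So if the even half of $\Delta_2$ had a puncture, all of $K$ would lie in the two balls adjacent to this half. This is impossible, since $K$ meets the odd half. The even half of $\Delta_2$ is therefore unpunctured. With the part of $D_0$ that it cuts off, it forms a disk in $Y^\circ$. The boundary of this disk can be pushed off $a$, and it is essential because $\partial D$ and $a_2$ form no bigon. This is a contradiction. $\square$

The next lemma finds a short boundary curve on a planar surface by averaging. Related finiteness and averaging arguments appear in [18], [11] and [12]. The twisting in steps 2 and 3 is modeled on the shortening argument of Rips and Sela [16].

**Lemma 4.** *Let $W$ be a region none of whose boundary spheres compresses in $W$. Cut $W^\circ$ along disjoint annuli bounded by essential curves of $\partial W$. Let $V$ be a resulting component, and let $R=V\cap\partial W$. There is a finite set $\mathcal H$ of curves in $R$ with the following property.*

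*Let $P\subset V$ be a connected planar surface with $m+1\ge2$ boundary curves, all in $R$, one of which is distinguished. Suppose that $P$ is incompressible and has no boundary compression along $R$. Then some product of Dehn twists, along annuli in $V$ with essential boundary in $R$, takes an undistinguished curve of $\partial P$ into $\mathcal H$, up to isotopy.*

*Proof.* Fix a metric on $R$. We show that, after twisting, $\partial P$ has total length $O(m)$, with constants independent of $P$. Then one of the $m$ undistinguished curves has bounded length, as required. We may assume that $R$ is not a union of annuli.

The double $DV$ of $V$ along $R$ is irreducible, with incompressible torus boundary. The double $DP$ is incompressible in it. For $g\in\pi_1(DV)$, let $\ell(g)$ be the translation length of $g$ on the tree dual to $DP$. For a closed curve in $R$, this is its geometric intersection number with $\partial P$. We say that $g$ is *controlled* if $\ell(g)=O(m)$, with a constant that may depend on $g$.

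The torus decomposition of $DV$ can be chosen invariant under the reflection [13], and its pieces are hyperbolic or Seifert fibered [19]. A Möbius band in $V$ with boundary in $R$ would cap off to a projective plane in $S^3$, so there is none. Hence the decomposition cuts $V$ along annuli and tori. Each of these annuli separates $V$, since it caps off to a sphere in $S^3$.

In a Seifert piece that meets $R$, the surface $R$ is horizontal or vertical. In the first case the half of the piece in $V$ is a product $\Phi\times I$, with $\Phi\times\partial I\subset R$. In the second case the half is Seifert fibered, and its fiber bounds a disk in $S^3$ outside $V$. It therefore has no exceptional fiber, and it is $B\times S^1$ with $B$ planar. No Seifert piece of $DV$ is the twisted $I$-bundle over the Klein bottle, so all base orbifolds have negative Euler characteristic.

1\. Isotope $DP$ to meet the decomposing tori minimally. Its part in each piece has Euler characteristic $O(m)$ in absolute value.

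In a hyperbolic piece, push any peripheral components into the cusps and straighten the others. This gives a singular surface of area $O(m)$. Averaging over small perturbations of a fixed loop $g$ gives a representative that meets this surface $O(m)$ times. This number bounds $\ell(g)$: in the cover corresponding to $\langle g\rangle$, at least $\ell(g)$ components of the lifted surface have nonzero intersection number with the lifted loop. So all elements of hyperbolic pieces are controlled.

In a Seifert piece, the surface is vertical, or horizontal with $O(m)$ sheets. So the fiber is controlled.

On a torus subgroup, $\ell$ is the absolute value of a homomorphism. A decomposing torus is adjacent to a hyperbolic piece or carries two different fibers. So all its elements are controlled.

2\. We now twist inside the pieces of $V$ that meet $R$. A twist inside one piece does not change $\ell$ on the others.

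In a piece $\Phi\times I$, the multicurve $\partial P$ meets $\Phi\times0$ in $O(m)$ arcs and curves, by step 1. Up to Dehn twists and parallel copies, there are finitely many systems of disjoint arcs and curves in the planar surface $\Phi$. So after twisting along vertical annuli, all elements of $\pi_1(\Phi)$ are controlled.

Next consider a piece $B\times S^1$ whose fiber $f$ has $\ell(f)>0$. Its group acts on the axis of $f$ by translations, through a homomorphism $\tau$ to $\mathbb Z$. Let $s_1,\dots,s_k$ be the boundary curves of $B$, oriented so that $\sum\tau(s_i)=0$. Those on tori disjoint from $R$ are controlled by step 1.

If the tori of $s_i$ and $s_j$ both meet $R$, join them by a vertical annulus with boundary in $R$. Twisting along it adds $\tau(f)$ to $\tau(s_i)$ and subtracts it from $\tau(s_j)$. So we can arrange $|\tau(s_i)|\le\ell(f)$ for all such $i$ but one. The relation controls the last one, and hence the whole group.

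3\. Call a decomposing annulus *crossed* if its core has $\ell>0$. There are finitely many possibilities for the set of crossed annuli. Cut $V$ along the tori and the uncrossed annuli, and let $V_0$ be a resulting component that meets $R$. If $V_0$ is a piece $B\times S^1$ with $\ell(f)=0$, it meets $R$ in annuli and needs no attention.

Otherwise $V_0$ is a tree of pieces glued along crossed annuli, and all elements of each piece $X$ are controlled. Apply this to fixed generators of $\pi_1(X)$ and their pairwise products. It gives a point $p_X$ of the dual tree which each generator moves by $O(m)$.

Let $X$ and $X'$ be adjacent along an annulus with core $a$. Both $p_X$ and $p_{X'}$ are within $O(m)$ of the axis of $a$. Twisting $k$ times along the annulus conjugates the groups on the side of $X'$, and replaces $p_{X'}$ by $a^kp_{X'}$. For a suitable $k$, this point is within $O(m)$ of $p_X$. We do this for all annuli of $V_0$, working outward from one piece. Then one point is moved by $O(m)$ by all generators, so all elements of $\pi_1(V_0)$ are controlled.

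Now $\partial P$ can be made disjoint from the boundaries of the uncrossed annuli. In each complementary subsurface of $R$, it has $O(m)$ components and meets each fixed closed curve $O(m)$ times. So its length is $O(m)$. $\square$

**Definition 4.** For each even $n$, fix $n$ points on the equator of the unit sphere. A *marking* of a sphere with $n$ punctures is an identification with this punctured sphere, up to isotopy and reflection in the equatorial plane.

A *window* in a region $Y$ is a region $W\subset Y$ with $\partial W=S\sqcup F$, where:

- $S$ is a union of marked spheres of $\partial Y$;
- $F$ lies in the interior of $Y$;
- each sphere of $F$ is far from each sphere of $S$.

The *type* of the window is the homeomorphism type of $(W,K\cap W,S)$, with the markings of $S$.

The point of the following lemma is that the finite set does not depend on the part of $Y$ beyond the window.

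**Lemma 5.** *For each type of window there is a finite set of essential curves in $S$ with the following property. If $W$ is a window of this type in a region $Y$ of any knot, and a sphere of $S$ compresses in $Y$, then one of these curves bounds a disk in $Y^\circ$.*

*Proof.* We use induction on $\sum(|F_i\cap K|-2)$, summed over the spheres $F_i$ of $F$.

If a sphere of $S$ compresses in $W$, one curve suffices. If a sphere of $F$ compresses in $W$, cut $W$ along a fixed compressing disk, and keep a part containing a sphere of $S$ that compresses in $Y$. This is a smaller window, of one of two types, and induction applies. So assume that no sphere of $\partial W$ compresses in $W$.

Choose a family $\mathcal A$ of disjoint annuli in $W^\circ$, each joining an essential curve of $S$ to an essential curve of $F$, whose boundary contains as many isotopy classes of curves as possible. Put the curves of $\partial\mathcal A\cap S$ in our finite set. We may then assume that none of them is null-homotopic in $Y^\circ$. By Lemma 3, applied to one annulus after another, there is a compressing disk $D$ for $S$ in $Y^\circ$ whose boundary misses $\partial\mathcal A$.

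Let $Z$ be the closure of $Y^\circ-W^\circ$. Call a curve of $F$ *null* if it is null-homotopic in $Z$. Call a connected planar surface $P\subset W^\circ$ *useful* if it has a distinguished boundary curve $c$ such that:

- all other boundary curves are null curves of $F$;
- $c$ is an essential curve of $S-\partial\mathcal A$, or a curve of $F$ that is not null.

Useful surfaces exist. If all curves of $D\cap F$ are null, take the outermost component of $D\cap W$. Otherwise, take an innermost curve that is not null. The component of $D-F$ just inside it cannot lie in $Z$, so it is useful.

Let $P$ be useful, with the fewest boundary curves. It is not a disk, it is incompressible, and its boundary curves are essential. We claim that it has no boundary compression along $F$ or along $S-\partial\mathcal A$.

If the compressing arc joins two different boundary curves, they are replaced by their band sum, and the result is useful. If the arc has both ends on $c$, then $P$ splits in two. At least one of the two new curves is again an admissible distinguished curve, and its surface is useful.

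If the arc has both ends on a null curve, then $P$ splits into $P_1\supset c$ and $P_2$, with new curves $h_1$ and $h_2$. If $h_2$ is not null, $P_2$ is useful. If $h_2$ is null, then so is $h_1$, and $P_1$ is useful. In every case the number of boundary curves drops, which proves the claim.

Next we isotope $P$ off $\mathcal A$. Arcs of $P\cap\mathcal A$ have both ends on $F$, so they are inessential in $\mathcal A$ and can be removed. Trivial circles can also be removed. Every loop in $P$ is null-homotopic in $Y^\circ$, so no core curve of $\mathcal A$ lies in $P$.

Thus $P$ lies in a component $V$ of $W^\circ$ cut along $\mathcal A$. By Lemma 4, a product of twists takes a null curve $h$ of $\partial P$ into a fixed finite set.

Twists along annuli with both ends in $S$ do not affect $h$. An annulus of $V$ joining $S$ to $F$ has both boundary curves peripheral in $V\cap\partial W$, by the maximality of $\mathcal A$. So its twist does not affect isotopy classes of curves there. We may therefore use only annuli with both ends in $F$. The resulting homeomorphism extends to $(W,K\cap W)$ and is the identity on $S$.

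By Dehn's lemma, $h$ bounds a disk in $Z$. Add a neighborhood of this disk to $W$. We get a window in $Y$, with the same $S$ and smaller complexity, whose type lies in a finite set determined by the type of $W$. Induction completes the proof. $\square$

## 4. Isotopies of bounded distortion

In this section we turn decompositions of a knot by spheres into curves, and changes of decomposition into isotopies.

**Definition 5.** A *system* for $K$ is a finite set of disjoint marked spheres, together with a choice of one complementary region as the *root*. Each other region has one *outer* sphere, which faces the root. The remaining boundary spheres of a region are *inner*. The *type* of a region is its class under orientation-preserving homeomorphisms of pairs that respect the markings. A system is *$C$-sparse* if each sphere is linked with at most $C$ others.

A *block* is the unit ball, or $\mathbb R^3\cup\infty$, with finitely many disjoint round holes and a piecewise smooth tangle. Each hole is identified with the unit ball by an orientation-preserving similarity. The tangle meets each boundary sphere transversely in the standard points. A family of blocks is *compact* if it has boundedly many holes and smooth arcs, and is compact in the $C^1$ topology.

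For each type of region, with a chosen outer sphere or with none, fix a *standard* block of that type in which the radii of the holes add up to at most $1/2$. The *model* of a system is the knot obtained by inserting the standard blocks of its regions into one another by the given similarities. The model of the empty system depends only on the knot type.

Two blocks of the same type, with corresponding outer spheres, are joined by a path of blocks. Indeed, after rounding corners, extend the equivalence over the holes by similarities and isotope it to the identity. By shrinking the holes, we can arrange that they move by similarities. Nearby blocks are joined by short paths. Hence all members of a compact family can be joined to their standard blocks within a larger compact family. When a block moves, the contents of its holes are carried along by similarities.

**Lemma 6.** *Let a knot be assembled from blocks in a compact family, along a $C$-sparse system. Suppose that the radii of the holes add up to at most $1/2$ in all blocks except the root and at most one other. Then its distortion is bounded in terms of $C$ and the family.*

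*Proof.* Summing a geometric series shows that the knot has length $O(r)$ inside any ball of the system of radius $r$. We regard the whole space as a ball with $r=1$.

Let $B$ be the smallest ball containing two given points $x,y$ of the knot, and let $r$ be its radius. Suppose that $|x-y|$ is less than a small fixed multiple of $r$. Then $x$ and $y$ lie in the union of the block of $B$ and the blocks immediately inside it. By compactness, $d_K(x,y)=O(|x-y|)$.

Otherwise it suffices to show that $d_K(x,y)=O(r)$. Among the next $C+1$ balls containing $B$, either we reach the whole space, or some ball $B'$ has its sphere unlinked from $\partial B$. In the latter case $K\cap B$ lies in one arc of $K\cap B'$. In both cases the radius of the larger ball is $O(r)$, which gives the bound. $\square$

From now on, bounds and finite sets depend only on $L$, unless stated otherwise.

**Lemma 7.** *Every knot of distortion at most $L$ is joined, by an isotopy of bounded distortion, to the model of a system with these properties:*

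(i) *the types of its regions lie in a finite set;*

(ii) *in each region, the outer sphere and each inner sphere are far from one another;*

(iii) *it is $C$-sparse, with $C$ bounded.*

*Proof.* Linear interpolation to a fine inscribed polygon changes distortion arbitrarily little. So by Lemma 2 we may assume that $K$ is a porous polygon of bounded distortion and diameter one.

By porosity there is a bounded $q$ such that, when any subarc is divided into $q$ equal parts, one part is free of vertices. The part of $K$ in a ball of radius $r$ lies in a subarc of length $O(r)$. So there is $\alpha<1$ such that, for $s\le r$, any $s$-separated set of vertices in this ball has $O((r/s)^\alpha)$ elements.

Given $s$, take balls of radius $4s$ around a maximal $s$-separated set of vertices. Whenever two balls meet, replace them by a ball that contains both and whose radius is at most the sum of their radii. A resulting radius $r$ satisfies $r=O(s(r/s)^\alpha)$, so $r=O(s)$. The final balls are disjoint, and they cover the $3s$-neighborhood of the vertices.

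Decrease each radius by an amount between $s$ and $2s$. The spheres in this range stay at distance at least $s$ from all vertices, so boundedly many edges come within $s/2$ of them. We can therefore choose each sphere uniformly far from tangency with every edge.

Do this for $s=s_k=s_0\lambda^k$, where $s_0$ and $\lambda$ are small constants, and call the result generation $k$. Each ball contains a vertex. For small $\lambda$, each ball $B'$ of generation $k+1$ lies well inside a ball $B$ of generation $k$. Moreover $K\cap B'$ lies in a subarc of length less than $s_k$ through a vertex, and hence in one arc of $K\cap B$. So nested spheres are unlinked. The radii of the balls of generation $k+1$ in $B$ add up to $O(\lambda^{1-\alpha}s_k)$, which is less than half the radius of $B$.

Stop at a generation, divisible by ten, in which every ball meets only the two edges at one vertex. Our system consists of the generations divisible by ten, rooted at the region containing $\infty$. The intermediate generations give (ii).

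Consider two disjoint balls of the system whose spheres are not inner spheres of the same region. One of them has a parent disjoint from the other, so their spheres are unlinked. This gives (iii).

Rescale a region to unit size. If it belongs to the last generation, it contains two segments whose angle is bounded below. Otherwise it is uniformly far from the vertices, so it contains boundedly many segments, and the distortion bound keeps them uniformly apart. In particular, the punctures on each sphere range over a compact set of configurations.

Slide the punctures to the standard points by isotopies supported in disjoint collars of the spheres, with bounded derivatives after rescaling. This keeps the distortion bounded, and the regions become blocks in a compact family. This gives (i). Finally, move the blocks to their standard positions one at a time. Lemma 6 bounds the distortion. $\square$

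When a marked sphere is compressed, we mark the two new spheres by a rule fixed once for each curve on each standard sphere.

**Lemma 8.** *A system given by Lemma 7 can be changed by a sequence of compressions into a system whose spheres are incompressible in $S^3-K$. Throughout the sequence, the types of the regions lie in a finite set, and the systems are $C'$-sparse with $C'$ bounded.*

*Proof.* We compress only along disks contained in current regions. A compression splits the region containing the disk in two, and adds a $2$-handle to the region across the sphere. So each current sphere *descends* from an original sphere, and each current region descends from an original region. An original sphere has boundedly many descendants, and their punctures are among its own. This gives sparseness.

1\. Let $Y$ descend from $X$. Then $Y$, with its markings, can be recovered as follows:

- attach a $2$-handle to $X$ for each compression made so far on a descendant of $\partial X$, whichever side the disk was on;
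- erase the arcs of $K\cap X$ that are not in $Y$;
- cap off the boundary spheres left without punctures.

This follows by induction. A compression from outside $Y$ attaches a $2$-handle. Suppose instead that a disk splits $Y$ into $Y_1$ and $Y_2$, and attach a $2$-handle along its boundary. Once the arcs of $Y_2$ are erased and its spheres capped, the disk and the core of the handle bound a ball, and we recover $Y_1$. Compressions of spheres outside $\partial Y$ affect only the parts that are capped. The identification can be taken to be the identity on the arcs of $Y$.

2\. Call the set of inner spheres of an original region a *family*. Let $\mathcal S$ be either the outer sphere of $X$ or the family of its inner spheres.

Carry out the construction of step 1 using only the handles belonging to $\mathcal S$. The result is a region $W\subset Y$. Its boundary consists of the descendants of $\mathcal S$ in $\partial Y$, and of copies of the other spheres of $\partial X$, which we push slightly into the interior. Erasing arcs only removes punctures, so by Lemma 7(ii), $W$ is a window in $Y$.

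The type of $W$ is determined by the type of $X$, a subset of its arcs, and the compressions made on descendants of $\mathcal S$. It does not depend on the compressing curves on the other spheres of $\partial X$.

3\. Whenever a current sphere compresses in an adjacent region $Y$, form the window in $Y$ whose marked boundary contains this sphere. Then compress along a curve given by Lemma 5.

The curve used lies on a descendant of some family. It belongs to a finite set that depends only on $L$ and on the earlier compressions within that family. Each family undergoes boundedly many compressions. By induction on their number, the sequence of compressing curves of a family has only finitely many possibilities. By step 1, so do the types of all regions that occur.

The process ends when no sphere compresses in an adjacent region. An innermost disk argument then shows that all the spheres are incompressible in $S^3-K$. $\square$

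*Proof of Theorem 1.* Bounds and finite sets may now depend on $L$ and $t$. We join each knot $K$ as in the statement to the model of the empty system. As this model depends only on the knot type, the theorem follows.

First, suppose that two systems differ by one compression, or by the deletion of one sphere. They agree outside a region $U$, which is a union of at most three regions of either system. If the root lies in $U$, we choose the new root in $U$.

In each of the two models, regard the part corresponding to $U$ as one block. These two blocks have the same type, so a path of blocks joins them, and this gives an isotopy between the models. If the types of the regions lie in a finite set, finitely many such paths suffice. If the systems are also uniformly sparse, Lemma 6 bounds the distortion. Each isotopy begins and ends at a model, so the bound does not depend on the number of changes.

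By Lemmas 7 and 8, we can therefore join $K$ with bounded distortion to the model of a $C'$-sparse system of incompressible spheres, with types in a finite set. It remains to delete these spheres. We use two known results.

- Eudave-Muñoz and Shor [4]: in a compact orientable irreducible $3$-manifold of Heegaard genus at most $g$, the number of disjoint, pairwise non-parallel incompressible surfaces with first Betti number less than $b$, other than boundary parallel disks and annuli, is bounded in terms of $g$ and $b$.
- Scharlemann and Schultens [17]: a connected sum of $n$ non-trivial knots has tunnel number at least $n$.

Two spheres with at least four punctures that are parallel in the knot exterior are linked. So the first result and sparseness bound the number of spheres with at least four punctures.

Call a region *trivial* if all its spheres have two punctures, and filling them with unknotted arcs gives the unknot. Any other region is adjacent to a sphere with at least four punctures, or contributes a non-trivial summand of $K$. By the second result, the number of non-trivial regions is bounded.

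As long as some trivial region has one or two boundary spheres, delete one of them. Such a region is a ball with an unknotted arc, or a product. The effect on its neighbor is to fill a twice-punctured hole trivially, or to change the marking of a twice-punctured sphere. A twice-punctured sphere has finitely many markings. So the types stay in a finite set, and the number of non-trivial regions does not change.

When this process stops, either the system is empty, or the tree of regions has boundedly many vertices of degree at most two. In both cases boundedly many spheres remain. Deleting them one at a time produces only finitely many types, and ends at the empty system. $\square$

*Proof of Corollary 1.1.* The unknot has tunnel number zero, and a round circle has distortion $\pi/2$. Apply Theorem 1 with $t=0$ and the distortion bound $\max(L,\pi/2)$. $\square$
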